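\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\FI}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CZ}{\mathcal{Z}}
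\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\Th}{\Theta}
\newcommand{\La}{\Lambda}
\newcommand{\hM}{\widehat M}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\jx}{\langle \xi\rangle}

\begin{document}

\title[Blow-up for the Boltzmann equation]{Finite-time blow-up for the Boltzmann equation with a collision kernel comparable to hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A smooth positive initial datum with Maxwellian tails is constructed for which the solution of the three-dimensional periodic Boltzmann equation develops infinite mass density in finite time. The collision kernel lies between two positive multiples of the hard-sphere kernel and coincides with it outside a compact range of relative speeds. More generally, every cutoff kernel of at most linear growth admits blow-up after the addition of a smooth, nonnegative, compactly supported function. The singularity is asymptotically self-similar and occurs at bounded velocities. It is formed by two counter-streaming beams which cool and heat each other.
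\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Global solutions of the spatially inhomogeneous Boltzmann equation come from two theories. Renormalized solutions \cite{DL} exist for large data, but their regularity is unknown, and a recent preprint \cite{OAI} asserts that they need not be unique. Solutions near a Maxwellian are unique and regular, but require a small datum. Starting from Ukai \cite{U}, the smallness has been imposed in weaker and weaker norms: in the spatially critical Besov space by Duan, Liu and Xu \cite{DLX}, and later as in \cite{DHWY,CSZ}. The question behind these works is whether smallness is needed at all, that is, whether a smooth solution for hard potentials with angular cutoff can become singular. We show that it can, for kernels obeying the same upper and lower bounds as these potentials.

We consider
\begin{equation}\label{BE}
\pa_tF+\xi\cdot\na_xF=Q_B(F,F),\qquad F(0)=F_0,
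\end{equation}
for $x\in\T^3=\R^3/\mathbb Z^3$ and $\xi\in\R^3$, where
\[
Q_B(F,F)=\int_{\R^3}\int_{\mathbb S^2}B(|\xi-\xi_*|,\cos\theta)\,(F'F'_*-FF_*)\,d\sigma d\xi_* .
\]
Here $d\sigma$ has total mass one, $\cos\theta=\sigma\cdot(\xi-\xi_*)/|\xi-\xi_*|$, and
\[
\xi'=\frac{\xi+\xi_*}2+\frac{|\xi-\xi_*|}2\sigma,\qquad
\xi'_*=\frac{\xi+\xi_*}2-\frac{|\xi-\xi_*|}2\sigma .
\]
Hard spheres correspond to $B=|\xi-\xi_*|$. In this representation the kernels of \cite{DLX} are $|\xi-\xi_*|^\gamma$, $0\le\gamma\le1$, times a bounded function of $\theta$. We write $x_\perp=(x_1,x_2)$, and likewise for velocities.

\begin{theorem}\label{main}
Let $B_1$ be a measurable kernel with $0\le B_1(r,\cos\theta)\le C(1+r)$. There are a nonnegative $b\in C_c^\infty((0,\infty)\times[-1,1])$, constants $T,a,\beta>0$, and a positive $F_0\in C^\infty(\T^3\times\R^3)$, equal to a global Maxwellian for large $|\xi|$, such that the following holds for $B=B_1+b$.

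\smallskip\noindent
{\rm(i)} Problem \eqref{BE} has a solution $0\le F\in C^\infty([0,T)\times\T^3\times\R^3)$. All its derivatives are $O(e^{-a|\xi|^2})$, locally uniformly in $t<T$. It is unique among nonnegative mild solutions with a Gaussian upper bound on compact time intervals.

\smallskip\noindent
{\rm(ii)} There is $0\le\Phi\in L^1(\R^3_\xi;C_0(\R^2))$ with $\int\Phi(0,\xi)d\xi>0$ such that
\[
\int_{\R^3}e^{a|\xi|^2}\sup_{|x_\perp|\le1/4}\Big|(T-t)F(t,x,\xi)-\Phi\Big(\frac{x_\perp}{T-t},\xi\Big)\Big|\,d\xi\le C(T-t)^\beta .
\]
In particular $(T-t)\int F(t,0,\xi)\,d\xi$ has a positive limit as $t\uparrow T$.
\end{theorem}

Some comments are in order. For $B_1=|\xi-\xi_*|^\gamma$ with $0\le\gamma\le1$ the theorem gives blow-up with
\begin{equation}\label{comparable}
|\xi-\xi_*|^\gamma\le B\le C|\xi-\xi_*|^\gamma .
\end{equation}
The function $\la^{2+\gamma}F(t/\la,x,\la\xi)$ solves the equation with kernel $\la^{-\gamma}B(\la r,\cos\theta)$. Hence one may arrange that $B$ is exactly the hard-sphere kernel at all relative speeds above a prescribed positive number, or at all those below one. Equation \eqref{BE} is a genuine Boltzmann equation, with binary elastic collisions, Galilean invariance, the conservation laws and the $H$-theorem. So these properties and \eqref{comparable} do not imply global regularity. Since $B^{3/2}_{2,1}\subset L^\infty$, the solution also leaves every bounded set of the periodic version of the space in \cite{DLX}.

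The theorem does not settle the case $b=0$. The constant in \eqref{comparable} is large, $b$ is not a product of a radial and an angular factor, and we do not claim that $B$ comes from an interaction potential. The solution is independent of $x_3$, so localized data in $\R^3$ are not covered.

We next recall related work. Global regularity for cutoff hard potentials was conjectured by Villani; see the account in \cite{JSWZZ}. The closest result is that of Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ}, who prove blow-up for $B=|\xi-\xi_*|^\gamma$ with $\sqrt3<\gamma\le2$. It was preceded by the result of Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCG} for the Landau equation in the same range. Both works lift the smooth Euler implosions of \cite{MRRS,SWWZ}, in which $F$ stays bounded and the temperature diverges. Golding, Henderson and Silvestre \cite{GHS} showed that the known implosions cannot be lifted when $\gamma<\sqrt3$. In our solution, by contrast, $F$ diverges and the velocity scale stays fixed. On the positive side, Zhu \cite{Zhu} proved global well-posedness for hard spheres in one space variable, and observed that his estimate extends to kernels satisfying \eqref{comparable} with $\gamma=1$. Theorem \ref{main} shows that for this class the restriction to one space variable is sharp. Designing the nonlinearity while keeping the conservation laws is in the spirit of Tao \cite{Tao}.

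The construction has three ingredients. First, the gas consists of two beams with velocities near $\pm Ne_3$, where $N$ is large. Frequent collisions at small relative speed keep each beam close to a local Maxwellian. Large-angle collisions between the beams send both particles away with transverse speed of order $N$, and so act as an absorption. If their rate depends sharply on the relative speed, they remove mainly the tails of the Maxwellians. This is the principle of evaporative cooling \cite{Hess}, and it lets $F$ grow without violating the $H$-theorem. Small-angle collisions between the beams convert axial energy into heat. As $N\to\infty$ one obtains a gas with adjustable cooling and heating.

Second, the Euler system for this gas has a smooth implosion with density of order $(T-t+|x_\perp|)^{-1}$ and bounded temperature. A static hot region, whose pressure rises like $(T-t)^{-1}$, compresses a small cold core. This is exactly the scaling of \eqref{BE} at fixed velocity, so the Knudsen number is constant in time.

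Third, we lift the implosion to an exactly self-similar solution of the Boltzmann equation, and show that it attracts a smooth periodic datum. Here we use the macro-micro decomposition \cite{LYY}, the damping of high derivatives in self-similar variables as in \cite{MRRS}, the passage between a Gaussian space and a larger one \cite{Ca,GMM}, and the smoothing of the twice iterated gain operator \cite{Vi,Guo}. A Gaussian region of logarithmic size is also used in \cite{JSWZZ}.

Section 2 fixes notation and Section 3 constructs the fluid solution. Sections 4 and 5 treat a reduced kinetic equation for one beam. Section 6 compares it with the full collision operator, Section 7 gives the self-similar solution, and Section 8 proves Theorem \ref{main}. Four elementary lemmas are proved in the Appendix.

\section{Notations and function spaces}

The letters $C,c$ denote positive constants, and $A\sim A'$ means $cA\le A'\le CA$. We fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $3/2$. A function of $y\in\R^2$ is a \emph{symbol of order $m$} if its $j$-th derivatives are $O(\jy^{m-j})$ for every $j$. Quadratic operators are extended to symmetric bilinear ones. Thus
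\[
Q_B(f,g)=Q_B^+(f,g)-\tfrac12f\nu_B[g]-\tfrac12g\nu_B[f],\qquad
\nu_B[f]=\iint Bf_*\,d\sigma d\xi_*,
\]
\begin{equation}\label{weak}
\int Q_B^+(f,g)\phi\,d\xi=\frac12\iiint Bfg_*(\phi'+\phi_*')\,d\sigma d\xi_*d\xi .
\end{equation}
For a weight $\mathfrak w(\xi)$ we put $X(\mathfrak w)=L^1(\mathfrak w\,d\xi;C_0(\R^2_y))$. Its norm $\int\mathfrak w\sup_y|f|\,d\xi$ is also used for functions that do not decay in $y$.

If $F=e^s\CF(s,y,\xi)$ with $e^{-s}=1-t$ and $y=e^sx_\perp$, then \eqref{BE} becomes
\begin{equation}\label{ss}
(\pa_s+\La)\CF=Q_B(\CF,\CF),\qquad \La=1+(y+\xi_\perp)\cdot\na_y .
\end{equation}
For $\nu(y,\xi)$ with $\inf\nu>-1$, the inverse of $\La+\nu$ on functions bounded in $y$ is
\begin{equation}\label{res}
\CT_\nu S(y,\xi)=\int_0^1\exp\Big(-\int_\la^1\nu(y_{\la'},\xi)\frac{d\la'}{\la'}\Big)S(y_\la,\xi)\,d\la,
\end{equation}
where $y_\la=\la y-(1-\la)\xi_\perp$. It preserves positivity, and $\CT_\nu(1+\nu)=1$.

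The velocity inside one beam is denoted by $w$, and $\La$ acts on functions of $(y,w)$ by the same formula. Let $\varphi\ge0$ be a smooth radial function on $\R^2$, supported in $\kappa_0\le|\kappa|\le2\kappa_0$, with $\int|\kappa|^2\varphi=3$. For even functions $k,q$ on $\R$ set
\begin{gather*}
k[f]=\int k(w_3+w_{*3})f(w_*)\,dw_*,\quad
\Pi f=\int\varphi(\kappa)\{f(w_\perp+\kappa,w_3)-f(w)\}d\kappa,\\
\CS_{k,q}(f,f)=-k[f]\,f+q[f]\,\Pi f .
\end{gather*}
Let $Q_{\rm M}$ be the collision operator with $B\equiv1$. The \emph{reduced equation} is
\begin{equation}\label{red}
\La G=\eps^{-1}Q_{\rm M}(G,G)+\CS_{k,q}(G,G).
\end{equation}

The parameters are chosen in this order: $k$, $q$ and the fluid solution; the jump length $\kappa_0$; the number $n$ of derivatives; $\eps$; the beam speed $N$; the coefficient $\eta$ of $B_1$; the period. In Sections 4--7 all functions are invariant under the simultaneous action of $O(2)$ on $y$ and on the transverse velocity.

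\section{Self-similar solution of the fluid system}

Let $\bar k(\Th)=(4\pi\Th)^{-1/2}\int k(\zeta)e^{-\zeta^2/4\Th}d\zeta$, and define $\bar q$ likewise. Let $M$ be the Maxwellian with density $R(r)$, velocity $(U(r)y/r,0)$ and temperature $\Th(r)$, where $r=|y|$. Put $W=r+U$ and $P=R\Th$. Gaussian integration by parts gives $\int w_3^2k[M]M\,dw=R^2(\Th\bar k+\Th^2\bar k')$. Consequently the moments of $\La M-\CS_{k,q}(M,M)$ against $1,w,|w|^2$ vanish if and only if
\begin{equation}\label{euler}
\begin{cases}
WR'+R(U'+W/r)=-R^2\bar k(\Th),\\
RWU'+P'=0,\\
W\Th'+\frac23\Th(U'+U/r)=R\{\bar q(\Th)-\frac13\Th^2\bar k'(\Th)\}.
\end{cases}
\end{equation}

\begin{proposition}\label{fluid}
There are even nonnegative $k,q\in C_c^\infty(\R)$, positive on $[1,2]$, and a solution of \eqref{euler} on $[0,\infty)$ with the following properties.

{\rm(a)} $R$, $\Th$ and $W/r$ are positive smooth functions of $r^2$. Near infinity $rR$, $U$, $\Th$ are smooth functions of $1/r$, and $rR$, $\Th$ have positive limits.

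{\rm(b)} $W-\sqrt{5\Th/3}$ has exactly one zero $r_s$, and its derivative is positive there. Moreover $\Th'>0$ on $(0,r_s]$, $U'(0)\ne0$, and $\bar k'(\Th(0))>0$.

{\rm(c)} The solutions of the linearization of \eqref{euler} that are $C^3$ up to $r=0$ form a space of dimension at most one. On either side of $r_s$, the solutions are spanned by two analytic ones and by one of the form $|r-r_s|^{\beta_s}Y(r)$, with $Y$ analytic, $Y(r_s)\neq0$ and $2<\beta_s<3$.
\end{proposition}

\begin{proof}
Put $l=\bar k/\Th$, $g=\bar q/\Th^2-\bar k'/3$, $V=W/r$, $Z=3r^2/(5\Th)$ and $D=U'$. With a dot denoting $W\frac d{dr}$, system \eqref{euler} reads
\begin{equation}\label{sys}
\dot V=V(1+D-V),\quad \dot P=-\tfrac53PV^2ZD,\quad
\dot\Th=\Th\CG,\quad\dot Z=Z(2V-\CG),
\end{equation}
where
\begin{gather*}
D=-\CA/\Delta,\qquad\CA=V-\tfrac25+\tfrac35P(l-g),\qquad\Delta=1-V^2Z,\\
\CG=Pg-\tfrac23(D+V-1)=\Gamma(\Th,P)-\tfrac23V^2ZD,\qquad
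\Gamma=\tfrac25+\tfrac15P(2l+3g).
\end{gather*}

\medskip\noindent\underline{\it Step 1: the sources.}
Let $e_j(\zeta)$ be the multiple of $\zeta^{2j}e^{-\zeta^2/4}$ with $\bar e_j(1)=1$, and let $E_j(\zeta)=\frac\zeta2\int_0^\zeta e_j$. In terms of $u=\log\frac{2\Th}{1+\Th}$ one has $\bar e_j=\Th^{-1/2}e^{(j+1/2)u}$ and $\bar E_j=\Th\bar e_j$. We take
\[
k=\Big(\frac{\zeta^2}{10}+\frac25e_{50}\Big)\chi\Big(\frac\zeta{\sqrt{\Th_c}}\Big),\qquad
q=\Big(\frac{19\zeta^4}{180}+\frac{a_1E_{50}+a_2E_{150}}3\Big)\chi\Big(\frac\zeta{\sqrt{\Th_c}}\Big).
\]
The free parameters are the central pressure $P_0$, close to $1$, a small $m\ge0$, and a large $L_0$. We set
\[
\Th_c=L_0m^{-\tau},\qquad\tau=\frac{2+4P_0}{5-P_0},\qquad V_0=\tfrac12(1-P_0l(1)),
\]
with no cutoff if $m=0$. The numbers $a_1,a_2$ are determined by the linear equations
\begin{equation}\label{tune}
\Gamma(1,P_0)=0,\qquad\pa_\Th\Gamma(1,P_0)=2V_0+\tfrac m3V_0(1-V_0)(1-2V_0).
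\end{equation}
For $(P_0,m)=(1,0)$ we have $V_0=\frac15$ and $5\Gamma(\Th,1)=\Th^{-3/2}e^{101u/2}\phi(u)$, where
\[
\phi(u)=6\Th^{3/2}e^{-101u/2}-19.2+10.1\,e^u+a_1+a_2e^{100u}.
\]
Then \eqref{tune} says $\phi(0)=0$ and $\phi'(0)=4$, with the unique solution $a_1=0.311$, $a_2=2.789$. So $a_1,a_2$ are positive and continuous for nearby parameters. Since $\log\Th=u-\log(2-e^u)$ is convex, so is $\phi$. Hence, at $(P_0,m)=(1,0)$,
\begin{equation}\label{Gpos}
\Gamma(\Th,1)>0\quad\text{for all }\Th>1 .
\end{equation}
The definitions also give, for $\Th>0$ and for $\Th\ge1$ respectively,
\begin{equation}\label{lg}
|l|+|g|\le C\min\Big\{1,\frac{\Th_c^{3/2}}{\Th^{3/2}}\Big\},\qquad
{\rm err}:=|l-\tfrac15|+|g-\tfrac65|\le\frac C{\Th^{3/2}}+Ce^{-c\Th_c/\Th}.
\end{equation}
The second bound persists on the complex disc of radius $\Th/2$ about $\Th$.

\medskip\noindent\underline{\it Step 2: the core.}
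Replace $Z$ by the variable $z$ defined by $Z=mz/\Th$, so that $\dot z=2Vz$. The system for $(V,P,\Th,z)$ makes sense also for $m=0$. It has the equilibrium $(V_0,P_0,1,0)$, with eigenvalues $-2V_0$, $0$, $\pa_\Th\Gamma$ and $2V_0$. An eigenvector for $2V_0$ with $z$-component $1$ must have $P$-component $\frac56mP_0V_0(1-V_0)$. As $P_0\pa_P\Gamma=-\frac25$, the second equation in \eqref{tune} says exactly that its $\Th$-component can be taken to be $1$. Lemma \ref{curve} gives a solution analytic in $z$, with $\Th=1+z+O(z^2)$, which depends continuously on the parameters.

For $(P_0,m)=(1,0)$ this solution has $P=1$, $\dot\Th=\Th\Gamma$ and $\dot V=V(\frac75-\frac35(l-g)-2V)$. By \eqref{Gpos}, $\Th$ increases to infinity, while $V$ stays positive and tends to $1$. Fix $z_1$ so large that $|V-1|$ and $1/\Th$ are small at $z=z_1$. For nearby parameters the same is true, $\pa_z\Th>0$ on $[0,z_1]$, and at $z_1$ we have $Z\sim m$ and $P=P_0+O(m)$.

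\medskip\noindent\underline{\it Step 3: the frozen system.}
Consider \eqref{sys} with $(l,g)=(\frac15,\frac65)$. It has the explicit solution $V=P=1$, $\dot Z=\frac45Z$, on which $\Th$ is proportional to $Z^{3/2}$. The equations for $(V,P,Z)$ have the equilibria $(V_\infty,P_0,0)$ with $V_\infty=\frac7{10}+\frac3{10}P_0$. There $\CG/(2V-\CG)=\tau$, and for $P_0=1$ the eigenvalues are $-2,0,\frac45$. Lemma \ref{curve} gives unstable curves $(V^u,P^u)(Z;P_0)$, defined for $0\le Z\le Z_1$, where $Z_1$ is small and fixed. The one with $P_0=1$ is the explicit solution.

Now multiply the vector field by $\Delta$ and use the coordinates $(V,P,\log\Th,Z)$. The surface $\{\CA=\Delta=0\}$ consists of equilibria. At $V=P=Z=1$ the linearization gives $\dot\CA=-2\CA$ and $\dot\Delta=\frac83\CA-\frac45\Delta$. The nonzero eigenvalues are therefore $-\frac45$ and $-2$, with ratio $\frac52$. By Lemma \ref{curve}, through every nearby equilibrium passes an analytic invariant curve belonging to the eigenvalue near $-\frac45$. Along it $\Delta$ has a simple zero, so it is an analytic solution of \eqref{sys}. These curves fill a hypersurface $\CM$ containing the explicit solution. We continue $\CM$ by the flow over $Z_1\le Z\le2$.

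We claim that $P_0\mapsto(V^u,P^u)(Z_1;P_0)$ is transversal to $\CM$ at $P_0=1$. The derivatives $v,\pi,d$ of $V^u,P^u,D$ with respect to $P_0$ satisfy
\[
\tfrac45Zv'=d-v,\qquad\tfrac45\pi'=-\tfrac53d,\qquad(1-Z)d=\tfrac35\pi-v .
\]
Thus $d=\sum d_jZ^j$ with
\[
d_0=\frac3{10},\qquad d_j=\frac{16j^2-25}{4j(4j+10)}\,d_{j-1}.
\]
The radius of convergence is $1$. The only singular point of the linear system on the unit circle is $Z=1$, so $d$ is not analytic there. A variation tangent to $\CM$ would be analytic at $Z=1$. This proves the claim.

\medskip\noindent\underline{\it Step 4: matching.}
Let $m>0$, and follow the solution of Step 2 from $z_1$, with $\log Z$ as time. Assume for the moment that $Z\le Z_1$, $\Th\le\Th_c/\sqrt{L_0}$ and that $V,P$ are near $1$. Then $\log\Th$ grows at a rate between $1$ and $2$, and $|P-P_0|\le CZ$. Also $V-V_\infty$ is damped at a rate at least $2$ and forced by $O(Z+{\rm err})$. Hence $|V-V_\infty|+Z+{\rm err}$ stays small and has bounded integral, and so $\Th\sim(Z/m)^\tau$. For large $L_0$ this closes the assumptions up to $Z=Z_1$, where $\Th\sim\Th_c/L_0$.

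The differences $\de_V=|V-V^u|$ and $\de_P=|P-P^u|$ start with sizes $O(1)$ and $O(m)$, and
\[
\frac{d\de_V}{d\log Z}\le-2\de_V+C(\de_P+{\rm err}),\qquad
\frac{d\de_P}{d\log Z}\le CZ(\de_V+\de_P+{\rm err}).
\]
Here ${\rm err}\le C(m/Z)^{3/2}+Ce^{-cL_0}$. It follows that at $Z_1$ both differences are $O(\de_*)$, where $\de_*=m+e^{-cL_0}$.

For $Z_1\le Z\le2$ and $\Th\sim\Th_c/L_0$, the true field multiplied by $\Delta$ is $O(\de_*)$-close to the frozen one on a fixed complex neighbourhood, by \eqref{lg}. By Lemma \ref{curve} it has a hypersurface of analytic solutions crossing $\Delta=0$. This hypersurface is $O(\de_*)$-close to $\CM$ and depends continuously on $P_0$. By transversality and the intermediate value theorem, our solution lies on it for some $P_0=1+O(\de_*)$. With this choice it extends analytically to $Z=2$, where $|V-1|+|P-1|\le C\de_*$.

\medskip\noindent\underline{\it Step 5: the far field.}
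Write $L_0=Z_2^{3/2}\Xi$ with $\Xi=\log^2Z_2$. For $Z\ge2$ and $V,P$ near $1$, the equations for $V,P,\log\Th$ in the time $\log Z$ are uniformly Lipschitz in $(V,P,l,g)$. Gronwall's lemma gives, for $2\le Z\le Z_2$,
\[
|V-1|+|P-1|\le CZ_2^C(m+e^{-c\Xi})\le Z_2^{-1},\qquad\Th\sim Z^{3/2}\Th_c/L_0,
\]
if $Z_2$ is large and then $m$ is small. Let $r_2,R_2,\Th_2$ be the values at $Z_2$, so that $\Th_c\sim\Xi\Th_2$. For $r\ge r_2$ assume $|V-1|\le\frac12$ and $\int_{r_2}^r(|D|+|V-1|)\frac{dr}r\le1$. From $rR'/R=-1-(D+Pl)/V$ and $l\ge0$ we get $R\le CR_2r_2/r$. Then \eqref{lg} yields
\[
P(|l|+|g|)\le C\Xi\frac{r_2}r,\qquad
r(\sqrt\Th)'\le C(|D|+|V-1|)\sqrt\Th+CR\Th_c^{3/2}.
\]
Hence $\Th\le C\Xi^3\Th_2$, $Z\ge cZ_2\Xi^{-3}(r/r_2)^2$ and $|D|\le C\Xi^4Z_2^{-1}(r_2/r)^2$. Since $rV'=D-(V-1)$, the assumptions improve and the solution is global. These bounds also show that $U$, $\log(rR)$ and $\log\Th$ converge. The system for them in the variable $1/r$ is regular at $1/r=0$. This proves (a).

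Property (b) follows from the construction, since $U'(0)$ is close to $-\frac45$ and $\bar k'(1)$ to $10.1$. By Step 2 the linearized system for $(V,P,\Th)$ has at $r=0$ the Frobenius exponents $-2$, $0$ and $\pa_\Th\Gamma/V_0$. The last one lies in $(2,3)$ by \eqref{tune}, so only the exponent $0$ can give a $C^3$ solution. At $r_s$ the residue matrix has rank one. Its nonzero eigenvalue is the ratio of the two nonzero eigenvalues of the equilibrium, which is close to $\frac52$. This proves (c).
\end{proof}

\section{Estimates on the linearized reduced equation}

Fix the solution of Proposition \ref{fluid}, let $M=R\hM$ be its Maxwellian, and write $\CS=\CS_{k,q}$. At each $y$ we use the norm $|h|_y^2=\int h^2\hM^{-1}dw$ and its inner product. In this norm
\begin{equation}\label{symb}
\hM,\quad y\cdot\na\hM,\quad M,\quad\La M\qquad\text{are symbols of orders }0,\,-1,\,-1,\,-2,
\end{equation}
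and they remain so after multiplication by $e^{C|w|}$. Let $\psi=(1,w,|w|^2)$. We recall the classical facts \cite[Ch.~7]{CIP} that $|Q_{\rm M}(f,g)|_y\le C|f|_y|g|_y$, that $Q^+_{\rm M}(\hM,\cdot)$ is compact, and that
\begin{equation}\label{gap}
-(Q_{\rm M}(\hM,h),h)_y\ge c|h|_y^2\quad\text{if }\int\psi h\,dw=0 .
\end{equation}

We truncate the velocities to
\[
\B=\{|w|\le\varrho\},\qquad\varrho=|\log\eps|^{3/4}.
\]
Thus $e^{C\varrho}$ is eventually smaller than any negative power of $\eps$. On the other hand $e^{-c\varrho^2}$ is \emph{negligible}, meaning $O(\eps^j)$ for every $j$. For $h$ supported in $\B$ we write
\[
h=\FP h+h^\perp,\qquad\FP h=\one_\B\hM\,\psi\cdot\al(y),\qquad\int\psi h^\perp dw=0 .
\]
The last condition is preserved by $\na=\na_y$. For $n\ge5$ let $\CH$ be the space of such $h$ with
\[
\|h\|^2=\sum_{j\le n}\int\jy^{2j-1}|\na^jh|_y^2\,dy<\infty .
\]
We use the same notation for functions of $y$ alone. Uniformly in $\eps$ one has $\|h\|\sim\|\al\|+\|h^\perp\|$. By Sobolev's inequality on dyadic annuli, the scalar space $\jy^{1/2}\CH$ is an algebra, and
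\begin{equation}\label{sob}
\int e^{c|w|^2}\sup_y\jy^{1/2}|h|\,dw\le C\|h\| .
\end{equation}
Define $\CQ(f,g)=\{\FI-\FP\}\one_\B Q_{\rm M}(f,g)$ and
\[
\CL h=-2\CQ(M,h^\perp),\qquad\CJ h=2\,\one_\B\CS(M,h),\qquad\CO=\La+\eps^{-1}\CL-\CJ .
\]
The domain of $\CO$ is $\{h\in\CH:\La h\in\CH\}$. The operators $\CL$, $\CJ\FP$ and $e^{-C\varrho}\CJ$ are symbols of order $-1$, uniformly in $\eps$. The dissipation and the norm for sources are
\begin{gather*}
d_j^2=\frac1\eps\int\jy^{2j-2}|\na^jh^\perp|_y^2\,dy,\qquad d^2=\sum_{j\le n}d_j^2,\\
[S]=\inf\big\{\|S_1\|+\sqrt\eps\,\|\jy^{1/2}S_2\|:\ S=S_1+S_2,\ \FP S_2=0\big\}.
\end{gather*}
Finally, the linearized fluid operator, with its maximal domain in $\CH$, is
\[
\CE\al=\int_{\R^3}\psi\,\big\{\La(\hM\psi\cdot\al)-2\CS(M,\hM\psi\cdot\al)\big\}dw .
\]

\begin{lemma}\label{compact}
Let $n$ be large. Suppose that, along a sequence $\eps\to0$, we have $\|h\|+d\le1$, $[\CO h]\to0$ and $\al\rightharpoonup0$ in $\CH$. Then $\|h\|+d\to0$. Moreover $\CE$ has closed range.
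\end{lemma}

\begin{proof}
Write $\CO h=S=S_1+S_2$, with a decomposition nearly attaining $[S]$. The moment equations are
\begin{equation}\label{mom}
(1+y\cdot\na)\int\psi h\,dw+\na\cdot\int w_\perp\psi h\,dw=\int\psi(\CJ h+S_1)\,dw .
\end{equation}
Split $\na^jh=H_j+E_j$ on $\B$, where $H_j=\hM\psi\cdot\na^j\al+\na^jh^\perp$ and $E_j$ is a sum of terms $\na^i\hM\,\psi\cdot\na^{j-i}\al$ with $i\ge1$. Then
\begin{equation}\label{diff}
(\La+j)H_j+(\La+j)E_j+\eps^{-1}\na^j\CL h=\na^j(\CJ h+S).
\end{equation}
We pair this with $\omega H_j$ for a weight $\omega(y)\ge0$. The integrations by parts are justified by Friedrichs' mollifier lemma.

\medskip\noindent\underline{\it The global estimate.}
Take $\omega=\jy^{2j-1}$. The first term gives
\begin{equation}\label{transp}
\iint\frac{\omega|H_j|^2}{\hM}\Big\{j-\frac12(y+w_\perp)\cdot\na\log\frac\omega{\hM}\Big\}dwdy,
\end{equation}
and the bracket is $\frac12+O(\langle w\rangle^3\jy^{-1})$. For the second term put $\al_1=(1+y\cdot\na)\al$ and use
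\[
(1+j+y\cdot\na)(\na^i\hM\,\na^{j-i}\al)=\na^i(y\cdot\na\hM)\,\na^{j-i}\al+\na^i\hM\,\na^{j-i}\al_1 .
\]
We express $\al_1$ by \eqref{mom}. By \eqref{symb}, every term of $(\La+j)E_j$ then either contains $S_1$, or contains at most $j$ derivatives of $h$ and a spare factor $\jy^{-1}$. The third term of \eqref{diff} has zero moments, so it only meets $\na^jh^\perp$. By \eqref{gap} it contributes at least $cd_j^2-Cd_j\sum_{i<j}d_i$. The source $S_2$ also meets only $\na^jh^\perp$. Every remaining error term that contains $h^\perp$ has a spare factor $\jy^{-1}$, and is at most $\sqrt\eps\,e^{C\varrho}d\|h\|=o(1)$. Therefore
\begin{equation}\label{glob}
\int\omega|H_j|^2_y\,dy+d_j^2\le C\sum_{i<j}d_i^2+C\sum_{i\le j}\int\jy^{2i-2}|\na^i\al|^2dy+o(1).
\end{equation}
The weights in the last sum are smaller than those of $\CH$ by a factor $\jy^{-1}$. By Rellich's theorem and induction, the left side tends to zero for $j\le n-1$. For $j=n$ it does too, once we show that $\na^n\al\to0$ in $L^2_{\rm loc}$.

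\medskip\noindent\underline{\it Location of the defect.}
Let $A^0=\int\hM\psi\otimes\psi\,dw$ and $A^l=\int(y+w)_l\hM\psi\otimes\psi\,dw$ for $l=1,2$. By \eqref{mom}, $\sum_lA^l\pa_l\al\to0$ in $H^{n-1}_{\rm loc}$. Away from the origin the symmetry gives $\na^n\al=\pa_r^n\al\otimes(y/r)^{\otimes n}$ up to lower derivatives. The eigenvalues of $A^r=\sum_l(y_l/r)A^l$ relative to $A^0$ are $W$ and $W\pm\sqrt{5\Th/3}$. Thus $\na^n\al\to0$ locally away from $r=0$ and $r=r_s$. Near $r_s$ the same holds except for the component along the eigenvector $e$ whose eigenvalue vanishes at $r_s$. For this vector
\[
e\cdot(\pa_rA^r)e=(W-\sqrt{5\Th/3})'\,e\cdot A^0e>0\quad\text{at }r=r_s .
\]

Near the origin, use as unknowns the variations $\pi$ of pressure and $u$ of transverse velocity, and those of entropy and axial velocity. The expressions $W\pa_r\pi+\frac53P\na\cdot u$ and $RW\pa_ru+\na\pi$ tend to zero in $H^{n-1}_{\rm loc}$. Since $u$ is radial, hence curl free, and $W(0)=0$, it follows that $\pi,u\to0$ in $H^n$ near the origin. The other two directions correspond to smooth vectors $e$ with $A^le=(Wy_l/r)A^0e$. For two such vectors, $e\cdot(\pa_iA^l)e'=W'(0)\de_{il}\,e\cdot A^0e'$ at $y=0$, and $W'(0)>0$.

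Let now $\omega\in C_c^\infty$ be equal to $1$ on a disc of radius larger than $r_s$. We have shown that, with $c_*>0$ independent of $n$,
\[
I:=\sum_{i,l}\int\omega\,(\pa_iA^l)\,\pa_l\na^{n-1}\al\cdot\pa_i\na^{n-1}\al\,dy\ge c_*\int\omega|\na^n\al|^2dy-o(1).
\]

\medskip\noindent\underline{\it The local estimate.}
Pair \eqref{diff}, for $j=n$, with $\omega H_n$ for this $\omega$. The collision term is at least $-o(1)$. All other terms containing $h^\perp$, $S$, $\na\omega$ or a lower derivative of $\al$ tend to zero. The term $n$ in \eqref{transp} and the leading part of $\La E_n$ add up to $nI+o(1)$, because
\[
\pa_iA^l=\de_{il}A^0+\int(y+w)_l\,\pa_i\hM\,\psi\otimes\psi\,dw .
\]
The rest of \eqref{transp} and the leading part of $\na^n\CJ h$ are at most $C_*\int\omega|\na^n\al|^2$, with $C_*$ independent of $n$. If $nc_*>C_*$, we conclude that $\int\omega|\na^n\al|^2\to0$.

For $\CE$ the same computation applies with $\B=\R^3$ and $h^\perp=0$, since pairing with $H_j$ then uses only the moment equations. Hence $\al\rightharpoonup0$ and $\CE\al\to0$ imply $\al\to0$, and so the range of $\CE$ is closed.
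\end{proof}

We fix such an $n$. A possible kernel of $\CE$ is compensated by varying $k$ and $q$.

\begin{lemma}\label{border}
There are even $k_1,q_1\in C_c^\infty(\{1<|\zeta|<2\})$ and a bounded linear functional $\ell$ on $\CH\times\R$ such that, with $\CS_1=\CS_{k_1,q_1}$, the system
\[
\CE\al=p\int\psi\,\CS_1(M,M)\,dw,\qquad\ell(\al,p)=0
\]
has only the trivial solution.
\end{lemma}

\begin{proof}
By parity in $w_3$ the axial velocity decouples, and it solves $Wu_3'+2P\bar k'(\Th)u_3=0$. By Proposition \ref{fluid}(b), a bounded solution vanishes. The other components solve the linearization of \eqref{euler}, and $\CH\subset C^3$. So $\dim\ker\CE\le1$ by Proposition \ref{fluid}(c), and a nonzero element of the kernel does not vanish identically near $0$. If $\CE$ is injective, take $k_1=q_1=0$ and $\ell=p$. Otherwise let $\al_0$ span the kernel and take $\ell=(\al,\al_0)_\CH$. It remains to find $k_1,q_1$ whose source is not in the range of $\CE$.

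Suppose there are none. The functions $\bar k_1$ are dense in $C^{n+1}(J)$ for every compact interval $J\subset(0,\infty)$. Indeed, a distribution annihilating them annihilates $\Th^{-1/2}e^{-\zeta^2/4\Th}$ for $1<\zeta<2$, hence for all complex $\zeta$, and so it is zero. Since the range is closed, it contains the sources in which $\bar k_1,\bar q_1$ are replaced by arbitrary smooth functions. Choose $r_1<r_s$ with $U'\ne0$ on $(0,r_1)$. As $\Th'>0$ on $(0,r_s]$, we can solve the linearized system in $C^3[0,r_s]$ with arbitrary right-hand sides from $C_c^\infty(0,r_1)$ in its first and third equations. After subtracting a multiple of $\al_0$, the solution vanishes near $0$.

Let $(\phi_1,\phi_2,\phi_3)\neq0$ be a solution of the adjoint system on $(0,r_s)$ which annihilates, in Green's formula, the two solutions analytic at $r_s$. Green's formula gives $\phi_1=\phi_3=0$ on $(0,r_1)$. Now test the adjoint system with a variation of $R$ that leaves $U$ and $P$ fixed. This gives $\phi_2WU'=0$ on $(0,r_1)$. So the adjoint solution vanishes, a contradiction.
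\end{proof}

\begin{lemma}\label{inv}
For small $\eps$ the map $(h,p)\mapsto\CO h-p\one_\B\CS_1(M,M)$ has a linear right inverse $S\mapsto(h,p)$ on $\CH$, with $\|h\|+|p|\le C[S]$.
\end{lemma}

\begin{proof}
Impose $\ell(\al,p)=0$. If the bound $\|h\|+d+|p|\le C[S]$ failed, there would be a sequence $\eps\to0$ with $\|h\|+d+|p|=1$ and $[S]\to0$. By \eqref{mom} every weak limit of $(\al,p)$ solves the system of Lemma \ref{border}, and so vanishes. This contradicts Lemma \ref{compact}.

We have added one unknown and one condition. It therefore suffices to show that $\CO$ is Fredholm of index zero for fixed $\eps$. For this we may use the norm of $L^2(\B)$ in $w$. Write $\CO=\La+\CD-\CK$ with
\[
\CD=R/\eps+k[M]-q[M]\one_\B\Pi\ge R/\eps .
\]
Then $\CK$ is a symbol of order $-1$ with values in the compact operators on $L^2(\B)$. Apply \eqref{transp} with $\hM$ replaced by $1$, and use $R/\eps\gg\varrho\jy^{-1}$. Induction on $j$ gives $\|h\|\le C_\eps\|(\La+\CD+\la)h\|$ for all $\la\ge0$. For large $\la$ this operator is invertible, because $-\La$ generates a semigroup and $\CD$ is bounded. By the method of continuity, $\La+\CD$ is invertible.

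Finally, $\CK$ is compact on the domain of $\La$. Indeed, suppose $h$ and $\La h$ are bounded in $\CH$. In the variables $(t,x_\perp)$ of \eqref{ss}, each $\na^jh$, $j\le n$, and its free-transport derivative are locally bounded in $L^2$. By the averaging lemma \cite{GLPS}, the velocity averages of $\na^jh$ are locally precompact in $L^2$. The decay of $\CK$ takes care of large $|y|$.
\end{proof}

\section{Solution of the reduced equation}

Put $k_p=k+pk_1$ and $q_p=q+pq_1$. These are nonnegative for small $|p|$. Let
\[
\CN_p(f,g)=\eps^{-1}\CQ(f,g)+\one_\B\CS_{k_p,q_p}(f,g),\qquad M_\B=\one_\B M .
\]

\begin{proposition}\label{model}
For small $\eps$ there are $G\in\CH$ and $p_*\in\R$ with
\[
\La G=\CN_{p_*}(G,G),\qquad\|G-M_\B\|+|p_*|\le\eps^{4/5}.
\]
The derivative of $(G,p)\mapsto\La G-\CN_p(G,G)$ at this point has a right inverse from $\CH$ to $\CH\times\R$, bounded uniformly in $\eps$.
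\end{proposition}

\begin{proof}
We have $Q_{\rm M}(M,\hM\psi)=0$, and the tails of $\hM\psi$ outside $\B$ are negligible. So, up to negligible terms that are affine in $h$, the equation for $G=M_\B+h$ is
\begin{multline*}
\CO h-p\one_\B\CS_1(M,M)\\=S_0+\eps^{-1}\CQ(h,h)+\one_\B\{\CS_{k_p,q_p}(h,h)+2p\CS_1(M,h)\}.
\end{multline*}
Here $S_0=\one_\B(\CS(M,M)-\La M)$ is a symbol of order $-2$, and $\FP S_0$ is negligible by \eqref{euler}. By \eqref{gap}, $h_1=\eps\CL^{-1}\{\FI-\FP\}S_0$ is $\eps$ times a symbol of order $-1$. Hence
\[
\|h_1\|+\|\CO h_1-S_0\|\le\eps e^{C\varrho}.
\]
Since $\FP\CQ=0$, we have $[\eps^{-1}\CQ(f,g)]\le C\eps^{-1/2}\|f\|\|g\|$. The other multilinear terms have norm at most $e^{C\varrho}$. So on $\|h\|+|p|\le\eps^{4/5}$ the right side has Lipschitz constant $O(\eps^{3/10})$ for the norm $[\,\cdot\,]$. Lemmas \ref{inv} and \ref{graves}, applied around $(h_1,0)$, give both assertions.
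\end{proof}

\section{Estimates on the collision operator}

Let $\omega$ now be a fixed smooth nonincreasing function, equal to $1$ for $r\le0$ and to $e^{-r}$ for $r\ge1$, and set $\omega_\eps(r)=\omega(r-2\varrho)$. Define
\begin{multline}\label{B0}
B_{0,p}(r,\cos\theta)=\eps^{-1}\omega_\eps(r)\,(1-\chi(Nr))\chi(r/N)\\
+k_p(r-2N)+4\pi N^2\varphi(N\theta)\,q_p(r-2N),
\end{multline}
where $\varphi$ is viewed as a function of $|\kappa|$. For large $N$ and small $|p|$ this is a nonnegative function in $C_c^\infty((0,\infty)\times[-1,1])$. We call its three parts \emph{short-range}, \emph{large-angle} and \emph{small-angle}, and write $Q_{0,p}$, $\nu_{0,p}$ for its operators.

Put $w=w(\xi)=(\xi_\perp,|\xi_3|-N)$. For $h\in\CH$ let $\tilde h(y,\xi)=h(y,w(\xi))$. Let $X=X(\mathfrak w)$ with
\[
\mathfrak w(\xi)=\min\{e^{|w|},\eps^{-2}\}\,e^{|\xi|^2/N^2}.
\]
In this section and the next, functions are also even in $\xi_3$. By \eqref{weak}, conservation of energy and \eqref{sob}, uniformly in $N$,
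\begin{equation}\label{bil}
\|Q^+_{0,p}(f,g)\|_X+\|f\nu_{0,p}[g]\|_X\le C\eps^{-3}\|f\|_X\|g\|_X,\qquad\|\tilde h\|_X\le C\|h\| .
\end{equation}
From now on $N\to\infty$ is taken first. The terms ``$o(1)$'' and ``negligible'' refer to the behaviour of $\limsup_N$ as $\eps\to0$.

Let $\bar\nu=\nu_{0,0}[\tilde M_\B]\ge0$ and $\CT=\CT_{\bar\nu}$. Call $\nu$ \emph{admissible} if $1+\nu\ge\frac9{10}(1+\bar\nu)$.

\begin{lemma}
For admissible $\nu$ one has
\begin{align}
\CT_\nu\jy^{-j}&\le C\big(\eps/\omega_\eps(|w|)\big)^j\qquad(0\le j\le1),\label{T1}\\
\CT_\nu\jy^{-1/2}&\le C\langle\xi_\perp\rangle^{-1/3},\label{T2}\\
\CT_\nu\jy^{-1}&\le C\langle\xi_\perp\rangle\jy^{-9/10}.\label{T3}
\end{align}
\end{lemma}

\begin{proof}
The short-range part gives $1+\bar\nu\ge c\eps^{-1}\omega_\eps(|w|)\jy^{-1}$. Together with $\CT_\nu(1+\nu)=1$ this proves \eqref{T1}. The exponential in \eqref{res} is at most $\la^{-1/10}$, which gives \eqref{T3}. The points $y_\la$ fill a segment starting at $-\xi_\perp$. Either its length exceeds $|\xi_\perp|/2$, or it stays at distance at least $|\xi_\perp|/2$ from the origin. Hence $\int_0^1\langle y_\la\rangle^{-3/2}d\la\le C\langle\xi_\perp\rangle^{-1}$, and H\"older's inequality gives \eqref{T2}.
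\end{proof}

After a large-angle collision, each velocity is uniformly distributed on a sphere of radius at least $N/2$. The mean of $\langle\xi_\perp\rangle^{-1/3}$ on such a sphere is $O(N^{-1/3})$. So by \eqref{weak}, \eqref{sob} and \eqref{T2}, the large-angle gain term $Q^+_{\rm la}$ satisfies
\begin{equation}\label{debris}
\|\CT_\nu Q^+_{\rm la}(|\tilde f|,|h|)\|_X\le C\eps^{-2}N^{-1/3}\|f\|\,\|h\|_X .
\end{equation}
This is the sense in which these collisions act as an absorption.

\begin{lemma}\label{consist}
For $f,h\in\CH$ and small $|p|$,
\[
\big\|\CT\big(Q_{0,p}(\tilde f,\tilde h)-\widetilde{\CN_p(f,h)}\big)\big\|_X\le C\eps^{-1}e^{-c\varrho^2}\|f\|\|h\|+\de_N,
\]
where $\de_N\to0$ as $N\to\infty$, uniformly for $f,h$ in compact subsets of $\CH$. The same holds for the derivatives in $p$.
\end{lemma}

\begin{proof}
Within one beam only the short-range part acts, and $\omega_\eps=1$ there. This part tends to $\eps^{-1}Q_{\rm M}(f,h)$. By \eqref{sob} and conservation of energy, $\one_{\B^c}Q_{\rm M}(f,h)$ is $O(e^{-c\varrho^2})$ in $X(e^{2|w|})$. The moments of $Q_{\rm M}$ vanish, so $\FP\one_\B Q_{\rm M}(f,h)$ is $O(e^{-c\varrho^2})$ as well.

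Between opposite beams, $|\xi-\xi_*|-2N=w_3+w_{*3}+O(\varrho^2/N)$. The large-angle loss term therefore tends to the $k_p$-part of $\CS_{k_p,q_p}$, and the gain term is covered by \eqref{debris}. In a small-angle collision the velocities change by $\pm(\kappa,0)+O(\varrho/N)$, and the measure $4\pi N^2\varphi(N\theta)d\sigma$ tends to $\varphi(\kappa)d\kappa$. This gives the $q_p$-part, whose portion outside $\B$ is $O(e^{-c\varrho^2})$. These limits hold in $X$ for continuous compactly supported $f,h$. By \eqref{bil} and density they hold uniformly on compact sets. All expressions are affine in $p$.
\end{proof}

Let $K^+h=2Q^+_{0,p_*}(\tilde G,h)$ and $K^-h=\tilde G\nu_{0,p_*}[h]$.

\begin{lemma}\label{split}
One has $|\nu_{0,p_*}[\tilde G]-\bar\nu|\le o(1)(1+\bar\nu)$. There is $C_0$, depending only on the fluid solution, with the following property. Given $\vartheta>0$, for large $\kappa_0$ there are operators
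\[
K^\pm_ah=\eps^{-1}\chi(\eps^{3/2}y)R(y)\int\mathsf k^\pm(y,w,w_1)h(y,w_1)\,dw_1
\]
such that, for all admissible $\nu$, in the operator norm of $X$,
\[
\|\CT_\nu K_a^\pm\|\le C_0,\qquad\|\CT_\nu(K^\pm-K_a^\pm)\|\le\vartheta+o(1).
\]
The kernels $\mathsf k^\pm$ do not depend on $\eps$ or $N$, are bounded with all their derivatives, and are supported in a fixed set $|w|,|w_1|\le\varrho_1$. The same estimate holds if $G$ is replaced by $|G|$ in $K^+$.
\end{lemma}

\begin{proof}
We use \eqref{weak}, with $\xi$ the variable of $h$ and $\xi_*$ that of $\tilde G$. Since $|w_*|\le\varrho$, the Gaussian factor of $\mathfrak w$ at an outgoing velocity is at most three times its value at $\xi$. Below, $G-M_\B$ enters only through its absolute value, and this gives the last assertion.

\medskip\noindent\underline{\it Short-range collisions.}
If $e^{|w|}\ge\eps^{-2}$, the kernel is $O(\eps e^{3\varrho})=o(1)$ and the first factor of $\mathfrak w$ cannot increase. Otherwise both particles are near the same point $\pm Ne_3$. Each outgoing velocity then satisfies $|w'|\le|w|+|w_*|$, so that
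\[
\omega_\eps(|w-w_*|)\le Ce^{2|w_*|}\omega_\eps(|w'|).
\]
By \eqref{sob} and \eqref{T1} with $j=\frac12$, the contribution of $G-M_\B$ to $\CT_\nu K^\pm$ is $O(\eps^{-1/2}\eps^{4/5})$. In the same way its contribution to the collision frequency is $O(\eps^{3/10})(1+\bar\nu)$. The two other parts of the frequency differ from those of $\bar\nu$ by $O(\eps^{4/5})$. This proves the first assertion.

By \eqref{T1} with $j=1$, the contribution of $M$ to the norm of $\CT_\nu K^\pm$ is at most the supremum in $w$ of
\[
Ce^{-|w|}+C\iint e^{-c|w_*|^2}e^{|w'|-|w|}\,d\sigma dw_* .
\]
This is bounded by a constant $C_0$, and it tends to zero as $|w|\to\infty$ by dominated convergence. At the cost of $\vartheta/4$ we may thus restrict $h$ to a fixed ball. At the cost of $o(1)$ we may then replace $M_\B$ by $M$ and the short-range kernel by $1/\eps$. Inserting $\chi(\eps^{3/2}y)$ costs $O(\eps^{1/2})$. By Carleman's representation, the kernel of $Q_{\rm M}^+(\hM,\cdot)$ is smooth off the diagonal. For bounded $w_1$ it is $O(|w-w_1|^{-1}e^{-c|w|^2})$, uniformly in $y$. Cutting off the diagonal and large $|w|$ costs another $\vartheta/4$ and defines $\mathsf k^+$. Cutting off $\hM$ defines $\mathsf k^-$.

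\medskip\noindent\underline{\it The other collisions.}
The large-angle gain term is covered by \eqref{debris}. The rest of $K^-$, and the small-angle gain of the particle $\xi_*$, are supported in $|w|\le2\varrho$. They contribute $O(\eps^{1/2})$ by \eqref{T1}. It remains to consider the small-angle gain of the particle $\xi$. Its total rate is at most $C\int\varphi\le C\kappa_0^{-2}$, with $C$ independent of $\kappa_0$. If $e^{|w|}\ge\eps^{-2}$, the contribution is therefore at most $C\kappa_0^{-2}\le\vartheta/2$. Otherwise the support of $q$ forces $|w_3|\le\rho_\eps$ with $\rho_\eps=\varrho+O(1)$. Then either $|w'|\le2\varrho$ or $|w'_\perp|\ge\varrho$. By \eqref{T1} and \eqref{T2} the contribution is at most $C(\kappa_0)(\eps^{1/2}+\varrho^{-1/3})=o(1)$.
\end{proof}

We fix $\vartheta\le\frac12$ with $(2C_0+3\vartheta)^2-4C_0^2\le\frac18$. This fixes $\kappa_0$ and $\varrho_1\geq1$ in terms of the fluid solution alone.

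\section{Existence of a self-similar solution}

\begin{proposition}\label{profile}
Let $\eps$ be small and then $N$ large. For all small $\eta\ge0$ there are $p_\eta$ and $0\le\Phi_\eta\in X$ such that $B_{0,p_\eta}\ge0$ and
\[
\La\Phi_\eta=Q_B(\Phi_\eta,\Phi_\eta),\qquad B=B_{0,p_\eta}+\eta B_1 .
\]
Moreover $(\Phi_\eta,p_\eta)\to(\Phi_0,p_0)$ as $\eta\to0$, $\int\Phi_\eta(0,\xi)d\xi>0$, and
\begin{equation}\label{decay}
\|\jx^2\Phi_\eta\|_X\le C,\qquad\|\one_{|y|\ge r}\Phi_\eta\|_X\le C_\eta r^{-1/3}.
\end{equation}
For almost every $\xi$, the function $\Phi_0(\cdot,\xi)$ is positive on $\R^2$.
\end{proposition}

\begin{proof}
\noindent\underline{\it Step 1: the case $\eta=0$.}
We seek a zero of
\[
\CZ(\Phi,p)=\Phi-\CT\{\bar\nu\Phi+Q_{0,p}(\Phi,\Phi)\}.
\]
By Proposition \ref{model} and Lemma \ref{consist}, $\CZ(\tilde G,p_*)$ is negligible. Let $\CZ'$ be the derivative at this point, and write $\CZ'(h,0)=h-Ah$. With $K_a=K_a^+-K_a^-$, Lemma \ref{split} gives $\|A-\CT K_a\|\le3\vartheta$. Hence
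\[
\|A^2-\CT K_a\CT K_a\|\le\tfrac18 .
\]
Insert \eqref{res} in $K_a\CT K_af$. The part with $\la\notin[\eps^3,1-\eps^3]$ has norm $O(\eps)\|f\|_X$. Call the rest $\tilde S_f$. In it we replace the transverse part of the intermediate velocity by $y_\la$ as variable of integration. The argument of $f$ then no longer depends on $(y,w)$. On $|w|\le\varrho_1$ the derivatives of $\bar\nu$ are $O(1/\eps)$, uniformly in $N$. Therefore $S_f$ is bounded in $C^{n+1}$ by $\eps^{-C}\|f\|_X$, and it is supported in $|y|\le2\eps^{-3/2}$, $|w|\le\varrho_1$. So for $\|f\|_X\le1$ we have $\|S_f\|\le\eps^{-C}$, and $S_f$ lies in a compact subset of $\CH$ independent of $N$.

Let $(h_f,p_f)$ be the image of $S_f$ under the right inverse of Proposition \ref{model}. By Lemma \ref{consist}, $\CZ'(\tilde h_f,p_f)-\CT\tilde S_f$ is negligible, uniformly for $\|f\|_X\le1$. Since $\CZ'(f+Af,0)=f-A^2f$, we obtain
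\[
\|\CZ'(f+Af+\tilde h_f,p_f)-f\|_X\le\tfrac12\|f\|_X .
\]
Thus $\CZ'$ has a right inverse of norm at most $\eps^{-C}$. By \eqref{bil} and Lemma \ref{graves}, $\CZ$ has a zero $(\Phi_0,p_0)$ at negligible distance from $(\tilde G,p_*)$, and its derivative there has a right inverse.

\medskip\noindent\underline{\it Step 2: adding $B_1$.}
In this step constants may depend on $\eps$ and $N$. Since the sign of $\Phi$ is not yet known, we put
\[
\nu\{\Phi\}=\nu_{0,p}[\Phi]+\eta\nu_{B_1}[|\Phi|],\qquad
\Psi_\eta(\Phi,p)=\CT_{\nu\{\Phi\}}Q^+_{B_{0,p}+\eta B_1}(\Phi,\Phi).
\]
Near $(\Phi_0,p_0)$ the frequency $\nu\{\Phi\}$ is admissible. By Lemma \ref{gain}, $\jx\Psi_\eta$ is bounded in $X$. The identity $\CT_\nu-\CT_{\nu'}=\CT_\nu(\nu'-\nu)\CT_{\nu'}$ shows that $\Psi_\eta-\Psi_0=O(\eta)$. Denoting differences between two arguments by $\de$, it also gives
\[
\de\Psi_\eta=\CT_\nu\big(\de Q^+-(\de\nu)\Psi_\eta\big).
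\]
Relative to $\|\de\Phi\|_X+|\de p|$, the bracket differs by $O(\eta)$ in $X$ from its value at $\eta=0$. That value is bounded in $\jx^{-1}X$, so replacing $\CT_\nu$ by its value at $\eta=0$ also costs $O(\eta)$. Thus $\Psi_\eta-\Psi_0$ has Lipschitz constant $O(\eta)$. Now
\[
\CZ=\{I+\CT(\nu_{0,p}[\Phi]-\bar\nu)\}(\Phi-\Psi_0),
\]
and the first factor is invertible by Lemma \ref{split}. So the derivative of $\Phi-\Psi_0$ at $(\Phi_0,p_0)$ has a right inverse. Lemma \ref{graves} gives solutions of $\Phi_\eta=\Psi_\eta(\Phi_\eta,p_\eta)$ converging to $(\Phi_0,p_0)$. Two applications of Lemma \ref{gain} give the first bound in \eqref{decay}.

\medskip\noindent\underline{\it Step 3: nonnegativity.}
Let $h$ be the negative part of $\Phi_\eta$, and $\nu=\nu\{\Phi_\eta\}$. Then
\[
h\le2\,\one_{\{\Phi_\eta<0\}}\CT_\nu Q_B^+(|\Phi_\eta|,h).
\]
For $\eta$ small in terms of $\eps$ and $N$, Lemma \ref{split} and \eqref{bil} give
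\[
\|h\|_X\le(\vartheta+o(1))\|h\|_X+\|\one_{\{\Phi_\eta<0\}}\CT_\nu K_a^+h\|_X .
\]
The function $\CT_\nu K_a^+h$ is supported in $|w|\le\varrho_1$. By \eqref{T1} and \eqref{T3} it is at most $C\min\{1,\eps^{-1}\jy^{-9/10}\}\|h\|_X$. This is $o(1)\|h\|_X$ for $|y|\ge\eps^{-3/2}$. On the other hand $M\ge c\jy^{-1}$ for $|w|\le\varrho_1$, while
\[
\int\sup_{|y|\le\eps^{-3/2}}\jy\,|\Phi_\eta-\tilde M_\B|\,d\xi\le C\eps^{4/5-3/4}.
\]
Hence, outside a set of velocities of measure $o(1)$,
\begin{equation}\label{most}
\Phi_\eta(y,\xi)>0\quad\text{for }|w|\le\varrho_1\text{ and all }|y|\le\eps^{-3/2}.
\end{equation}
It follows that $\|h\|_X\le(\vartheta+o(1))\|h\|_X$, and so $h=0$. In particular $\Phi_\eta$ solves the Boltzmann equation, and $\int\Phi_\eta(0,\xi)d\xi>0$.

Let $\Omega$ be the set of $\xi$ for which $\Phi_0(\cdot,\xi)>0$ everywhere. By \eqref{res} and continuity in $y$, $\xi\in\Omega$ as soon as $\Phi_0(-\xi_\perp,\xi)>0$. So by \eqref{most}, $\Omega$ fills the unit ball about $Ne_3$ up to measure $o(1)$. Let $Q^+$ be the gain operator with kernel $\one_{[1/2,4]}(r)$. By \eqref{res}, $\Omega$ contains almost every point where $Q^+(\one_\Omega,\one_\Omega)>0$. If $O$ is a ball of radius at least one, then $Q^+(\one_O,\one_O)\ge c>0$ on a strictly larger concentric ball. Carleman's representation also gives $\|Q^+(f,g)\|_{L^\infty}\le C\|f\|_{L^\infty}\|g\|_{L^2}$. Thus, up to null sets, $\Omega$ contains the unit ball about $Ne_3$, and then balls of every radius.

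\medskip\noindent\underline{\it Step 4: decay.}
Let $\mu(r)=\|\one_{|y|\ge r}\Phi_\eta\|_X$, which tends to zero. If $|y|\ge r\ge8$, the set of $\la$ with $|y_\la|\le r^{2/3}$ has measure at most $4r^{-1/3}$. So \eqref{res} and Lemma \ref{gain} give
\[
\mu(r)\le Cr^{-1/3}+C\mu(r^{2/3})^2 .
\]
Choose $r_1$ large with $C\mu(r_1)\le\frac14$. For small $j>0$ we have $C\mu(r)\le\frac12r^{-j}$ on $[r_1,r_1^{3/2}]$, and the inequality propagates this to all $r\ge r_1$. Each further use improves $j$ to $\min\{\frac43j,\frac13\}$. This completes the proof of \eqref{decay}.
\end{proof}

\section{Proof of finite-time blow-up}

Now $\eps$ and $N$ are fixed, and we drop all symmetry assumptions. The weight $\mathfrak w$ is comparable to $e^{|\xi|^2/N^2}$. Set $\|h\|_\beta=\sup_{s\ge0}e^{\beta s}\|h(s)\|_X$.

\begin{lemma}\label{stable}
There are $\beta\in(0,\frac13)$, $C>0$ and $\psi_1,\dots,\psi_J\in C_c^\infty(\R^2\times\R^3)$ with the following property. Let $\Phi^\flat$ be close to $\Phi_0$ in $X$, and let $S\in C([0,\infty);X)$ satisfy $\|S\|_\beta<\infty$. Then
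\[
(\pa_s+\La)h=2Q_{0,p_0}(\Phi^\flat,h)+S,\qquad h(0)=\Phi^\flat\sum_jc_j\psi_j
\]
has a solution $(h,c)$, linear in $S$, with $\|h\|_\beta+|c|\le C\|S\|_\beta$.
\end{lemma}

\begin{proof}
The operator $-\La-\nu_{0,p_0}[\Phi_0]$ generates a strongly continuous semigroup $E(s)$ on $X$, of norm at most $e^{-s}$. Let $Kh=2Q^+_{0,p_0}(\Phi_0,h)-\Phi_0\nu_{0,p_0}[h]$. Approximate $\Phi_0$ by test functions and remove the diagonal in Carleman's representation. This exhibits $K$ as a norm limit of operators with continuous compactly supported kernels $\mathsf k(y,\xi,\xi_1)$. For two such operators, $K_1E(s)K_2$ is compact when $s>0$, by the change of variables in Step 1 of Section 7 and the Arzel\`a--Ascoli theorem. Hence $KE(s)K$ is compact.

Strong integrals of compact operators are compact \cite[Theorem C.7]{EN}. So, as in \cite{Vi}, the semigroup of the linearization at $\Phi_0$ differs by a compact operator from the first two terms of its Dyson series. These terms are $O((1+s)e^{-s})$, so the essential growth bound is at most $-1$. Consequently \cite[Section V.3]{EN} there are $\beta\in(0,\frac13)$, $\de>0$ and a spectral projection $\Pi_u$ of finite rank with the following properties. On $\ker\Pi_u$ the semigroup is $O(e^{-(\beta+\de)s})$. On the range of $\Pi_u$ its inverse is $O(e^{(\beta-\de)s})$.

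Since $\Phi_0(\cdot,\xi)>0$ for almost every $\xi$, the products of $\Phi_0$ with test functions are dense in $X$. Choose $\psi_j$ so that the $\Pi_u(\Phi_0\psi_j)$ form a basis of the range of $\Pi_u$. Then so do the $\Pi_u(\Phi^\flat\psi_j)$. For the equation with $\Phi_0$ in the collision term, solve for $\Pi_uh$ backward from $s=\infty$. This determines $c$. Then solve for $(I-\Pi_u)h$ forward from $s=0$. A Neumann series absorbs $2Q_{0,p_0}(\Phi^\flat-\Phi_0,h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first work with $B=B_{0,p_\eta}+\eta B_1$ and a large period $L$. In \eqref{ss} this means period $Le^s$ in $y$. All functions below are, in the original variables, continuous in $t$ with values in $L^1(\mathfrak w\,d\xi;C(\R^2/L\mathbb Z^2))$. The superscript ``per'' denotes the sum over translates by $Le^s\mathbb Z^2$. This operation commutes with $\pa_s+\La$. Put
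\[
\CF^\sharp=\big(\chi(4e^{-s}y/L)\,\Phi_\eta\big)^{\rm per},\qquad
{\rm Res}=Q_B(\CF^\sharp,\CF^\sharp)-(\pa_s+\La)\CF^\sharp .
\]
On the central cell ${\rm Res}=(\chi^2-\chi)Q_B(\Phi_\eta,\Phi_\eta)-4e^{-s}L^{-1}(\xi_\perp\cdot\na\chi)\Phi_\eta$. By \eqref{decay} and Lemma \ref{gain}, $\|\jx{\rm Res}\|_\beta\le C_\eta L^{-1/3}$.

Let $\de>0$ be small. Choose $0\le\Phi^\flat\in C_c^\infty$ with $\|\jx(\Phi^\flat-\Phi_0)\|_X\le\de$, and a global Maxwellian $\mu_0$ with $\|\jx\mu_0\|_X\le\de$. Then choose $\eta>0$ small and $L$ large so that
\[
\eta+|p_\eta-p_0|+\|\jx{\rm Res}\|_\beta+\sup_s\|\jx(\CF^\sharp-\Phi^{\flat,\rm per})\|_X\le2\de .
\]
The initial datum will be
\begin{equation}\label{datum}
\CF(0)=\mu_0+\Big(\Phi^\flat\big(1+\textstyle\sum_jc_j\psi_j\big)\Big)^{\rm per},
\end{equation}
with $c$ to be determined.

Let $\CU_\nu(h_0,S)$ solve $(\pa_s+\La+\nu)h=S$, $h(0)=h_0$. If $\nu,\nu'\ge-\frac12$, integration along characteristics gives
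\begin{equation}\label{U}
\begin{split}
\|\CU_\nu(h_0,S)\|_\beta&\le C(\|h_0\|_X+\|S\|_\beta),\\
\|(\CU_\nu-\CU_{\nu'})(h_0,S)\|_\beta&\le C\sup\frac{|\nu-\nu'|}{\jx}\,\big(\|\jx h_0\|_X+\|\jx S\|_\beta\big).
\end{split}
\end{equation}
For $\CF=\CF^\sharp+h$, the equation $(\pa_s+\La+\nu\{\CF\})\CF=Q_B^+(\CF,\CF)$ reads
\begin{gather}
h=\CU_{\nu\{\CF\}}\big(\CF(0)-\CF^\sharp(0),\,S(h)\big),\label{fix}\\
S(h)=Q_B^+(2\CF^\sharp+h,h)-(\nu\{\CF\}-\nu\{\CF^\sharp\})\CF^\sharp+{\rm Res}.\notag
\end{gather}
By Lemma \ref{gain} and \eqref{decay}, $h\mapsto\jx S(h)$ is Lipschitz on the unit ball, uniformly in $\de$. Define
\begin{gather*}
\nu^\flat=\nu_{0,p_0}[\Phi^{\flat,\rm per}],\qquad
K^\flat h=2Q_{0,p_0}(\Phi^{\flat,\rm per},h)+\nu^\flat h,\\
\CA^\flat(h,c)=\CU_{\nu^\flat}\big((\Phi^\flat\textstyle\sum_jc_j\psi_j)^{\rm per},K^\flat h\big).
\end{gather*}
On $\|h\|_\beta+|c|=O(\de)$ we have $|\nu\{\CF\}-\nu^\flat|\le C\de\jx$, and $S-K^\flat$ has Lipschitz constant $O(\de)$. So by \eqref{U} the right side of \eqref{fix} differs from $\CA^\flat$ by a map with Lipschitz constant $O(\de)$, whose value at zero is $O(\de)$.

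The map $(h,c)\mapsto h-\CA^\flat(h,c)$ has a right inverse bounded independently of $\de$. Indeed, given a periodic $f$, apply Lemma \ref{stable} with $S$ the part of $K^\flat f$ in the central cell, and call the solution $(h_1,c)$. Both $\Phi^\flat$ and $B_{0,p_0}$ have compact support. Hence $h_1$ is supported in $|\xi|\le C_\de$, $|y|\le C_\de e^s$. For $L$ large compared with $C_\de$ its translates do not interact, and $h=f+h_1^{\rm per}$ satisfies $h-\CA^\flat(h,c)=f$.

By Lemma \ref{graves}, \eqref{fix} has a solution with $\|h\|_\beta+|c|\le C\de$. For small $\de$ the datum \eqref{datum} is positive and smooth, and equals $\mu_0$ for large $|\xi|$. The negative part of $\CF$ satisfies $\|\CF_-(s)\|_X\le C\int_0^s\|\CF_-\|_X$, so it vanishes. Thus $\nu\{\CF\}=\nu_B[\CF]$, and $\CF$ solves \eqref{ss}.

Therefore $F=e^s\CF$ is a nonnegative $L$-periodic solution of the Boltzmann equation for $0\le t<1$. By Lemma \ref{smooth} it is smooth and unique. The function $\eta LF(Lt,Lx,\xi)$ solves \eqref{BE} on $\T^3$ with the kernel $B_1+b$, where $b=\eta^{-1}B_{0,p_\eta}$. Since $\CF^\sharp=\Phi_\eta$ for $|y|\le Le^s/4$, the bound on $\|h\|_\beta$ is assertion (ii), with $T=1/L$, $\Phi=\eta\Phi_\eta$ and any $a<N^{-2}$.
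\end{proof}

\section{Appendix}

The first two lemmas are classical; they go back to Poincar\'e and to Graves.

\begin{lemma}\label{curve}
Let $\mathcal V$ be a holomorphic vector field near $0\in\mathbb C^d$ with $\mathcal V(0)=0$. Let $\mathcal V'(0)e=\mu e$ with $\mu\ne0$, and suppose that $j\mu$ is not an eigenvalue for any integer $j\ge2$. Then $\mu zY'=\mathcal V(Y)$ has a unique holomorphic solution $Y=ze+O(z^2)$ near $z=0$. On a fixed disc it depends analytically, hence in a locally Lipschitz way, on $(\mathcal V,\mu,e)$.
\end{lemma}

\begin{proof}
The matrices $(j\mu-\mathcal V'(0))^{-1}$, $j\ge2$, are uniformly bounded. So the equation for $Y-ze=\sum_{j\ge2}Y_jz^j$ is a contraction on $\sum|Y_j|r^j\le r^{3/2}$ for small $r$.
\end{proof}

\begin{lemma}\label{graves}
Let $\CZ$ take values in a Banach space, and let the linear map $D$ have a right inverse $D^{-1}$ of norm at most $A$. Suppose that $\CZ-D$ has Lipschitz constant at most $1/(2A)$ on the closed ball of radius $2A\|\CZ(0)\|$. Then $\CZ$ has a zero in that ball. Every linear map within distance $1/(2A)$ of $D$ has a right inverse of norm at most $2A$.
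\end{lemma}

\begin{proof}
The map $f\mapsto f-\CZ(D^{-1}f)$ is a contraction of $\{\|f\|\le2\|\CZ(0)\|\}$. The last assertion follows from a Neumann series.
\end{proof}

In the remaining lemmas $0\le B\le C(1+|\xi-\xi_*|)$, and $|f|_a=\int e^{a|\xi|^2}\sup|f|\,d\xi$, where the supremum is over the space variable. The next one is a Povzner estimate of the type introduced in \cite{Bo}.

\begin{lemma}\label{gain}
For $a>0$ and $j\ge0$,
\[
|\jx^{j+1}Q_B^+(f,g)|_a\le C|\jx^jf|_a|\jx^jg|_a,\qquad|\nu_B[f]|\le C\jx|f|_a .
\]
\end{lemma}

\begin{proof}
Let $E=|\xi|^2+|\xi_*|^2$. Under $d\sigma$, each of $|\xi'|^2$ and $|\xi_*'|^2$ is uniformly distributed on a subinterval of $[0,E]$ centred at $E/2$. By convexity,
\[
\int e^{a|\xi'|^2}d\sigma\le\int_0^1e^{aEt}dt\le\frac{Ce^{aE}}{1+E}.
\]
Since $B\langle\xi'\rangle\le C(1+E)$ and $\langle\xi'\rangle\le\jx\langle\xi_*\rangle$, the first bound follows from \eqref{weak}. The second is immediate.
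\end{proof}

\begin{lemma}\label{smooth}
Nonnegative mild solutions on $[0,t_1]$ with $\sup_t|F(t)|_a<\infty$ for some $a>0$ are determined by their data. If all derivatives of $F_0$ have finite norm $|\cdot|_a$, then $F$ is smooth and all its derivatives are $O(e^{-a'|\xi|^2})$ for every $a'<a$.
\end{lemma}

\begin{proof}
The difference $h$ of two solutions $F,F_1$ satisfies
\[
(\pa_t+\xi\cdot\na_x+\nu_B[F])h=Q_B^+(F+F_1,h)-F_1\nu_B[h].
\]
By Lemma \ref{gain} the right side is at most $C|h|_{a'}$ in the norm $|\cdot|_{a'}$. As $\nu_B[F]\ge0$, Gronwall's lemma gives uniqueness.

The equation is invariant under translations in $x$ and under the Galilean shifts $(x,\xi)\mapsto(x+tu,\xi+u)$. A difference quotient of any order with respect to these shifts solves an equation of the same form. There $F_1$ is a shift of $F$, and there are additional terms, bilinear in quotients of lower order. We argue by induction, lowering the exponent slightly at each order. This bounds all the quotients in $|\cdot|_{a'}$. Sobolev's inequality gives the pointwise bounds, and the equation gives the time derivatives.
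\end{proof}

\end{document}
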